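\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\lk}{\operatorname{lk}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\fcr}{\operatorname{fcr}}
\newcommand{\n}{\mathbf{n}}

\begin{document}

\title{Conway mutation does not preserve the crossing number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct hyperbolic knots that differ by one Conway mutation and have different crossing numbers, and we show that several mutations can change the crossing number by any amount. A count of faces on the Turaev surface, combined with hyperbolic Dehn filling, shows that long coherent twist regions appear in every minimal diagram. This reduces the problem to a calculation with a weighted ribbon graph on seven vertices.
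\end{abstract}

\maketitle

\section{Introduction}

Conway \cite{Conway} introduced the operation now called \emph{mutation}. One chooses a ball whose boundary meets a knot $K$ in four points, and replaces its contents after a rotation by $\pi$ that exchanges these points in pairs. Mutant knots have the same double branched cover, colored Jones polynomials \cite{MT}, hyperbolic volume \cite{Ruberman}, odd Khovanov homology \cite{Bloom} and Khovanov homology modulo two \cite{Bloom,Wehrli}. To our knowledge, it has been unknown whether they also have the same crossing number $c(K)$. They do when one of them is alternating, by Menasco's description of Conway spheres \cite{Menasco} and the minimality of reduced alternating diagrams \cite{Kauffman,Murasugi,Thistlethwaite}. Garoufalidis, Li, Tubbenhauer and Zhang \cite{GLTZ}, extending Stoimenow's tables \cite{Stoimenow}, classified the prime knots with at most sixteen crossings up to mutation and found no mutant pair with different crossing numbers. Our main theorem shows that such pairs exist.

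\begin{theorem}
\label{thm:main}
For each $k\geq 1$ there are infinitely many pairs of hyperbolic knots $K$ and $K'$ such that $K'$ is obtained from $K$ by mutations in $k$ disjoint balls and
$$c(K')=c(K)+k.$$
In particular, a single mutation can change the crossing number of a knot.
\end{theorem}

\begin{corollary}
The double branched cover, the colored Jones polynomials, the hyperbolic volume, odd Khovanov homology and Khovanov homology modulo two, taken together, do not determine the crossing number of a hyperbolic knot up to any bounded additive error.
\end{corollary}

The difficulty is the lower bound on $c(K')$. Turaev \cite{Turaev} introduced his surface in order to bound crossing numbers by the Jones polynomial. The Jones polynomial and Khovanov homology of a diagram can be read from its all-$A$ ribbon graph $\mathbb{D}$ on that surface \cite{DFKLS,DL}, and Dasbach and Lowrance \cite[Section 8]{DL} bound the maximal polynomial grading of $\widetilde{Kh}(\mathbb{D})$ by $|E(\mathbb{D})|+|F(\mathbb{D})|-1$. A numerical bound that comes from a mutation invariant cannot separate $c(K)$ from $c(K')$. We use this bound in another way: when it is nearly attained and $|F(\mathbb{D})|$ is nearly as large as possible, it dictates the shape of the diagram.

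Fix an oriented link diagram with $r$ boxes, each containing two parallel strands oriented in the same direction. For $\n=(n_1,\dots,n_r)$, let $L(\n)$ be the link with $n_x$ positive crossings in the box $x$, and let $C_x$ be a small circle around the two strands of that box. The parities of the $n_x$ are fixed throughout, and \emph{for large $\n$} means whenever $\min_x n_x$ is sufficiently large.

\begin{theorem}
\label{thm:visible}
Suppose that $L(\n)\cup C_1\cup\dots\cup C_r$ is hyperbolic. For large $\n$, every minimal diagram of $L(\n)$ has $r$ disjoint twist regions whose crossing circles form a link isotopic to $C_1\cup\dots\cup C_r$ in the complement of $L(\n)$.
\end{theorem}

Theorem \ref{thm:visible} allows us to build the vertices of a graph into a knot. Let $G$ be a graph embedded in $S^3$, with a positive integer weight $\omega(e)$ on each edge. The \emph{cost} of a drawing of the abstract graph $G$ in the sphere is the sum of $\omega(e)\omega(f)$ over all crossings between distinct edges $e$ and $f$. Call a drawing \emph{faithful} if any two disjoint cycles $Z$ and $Z'$ of $G$ cross at least $2|\lk(Z,Z')|$ times in it, and let $\fcr(G)$ be the least cost of a faithful drawing. In Section \ref{section:construction} we associate a knot $K_n$, for each odd $n$, to a diagram $\mathcal{D}$ of $G$. The construction requires a parity and connectivity condition on $G$ that we call admissibility.

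\begin{theorem}
\label{thm:graphs}
Let $\mathcal{D}$ be a diagram of an admissible weighted spatial graph $G$ whose exterior is a handlebody. Let $\beta_n$ be the number of crossings in the boxes of $K_n$. For all large odd $n$, the knot $K_n$ is hyperbolic and
$$\fcr(G)\leq c(K_n)-\beta_n\leq\cost(\mathcal{D}).$$
\end{theorem}

We then exhibit two mutant spatial graphs for which these bounds are sharp, with values $509$ and $510$. In the cheapest diagram of the first graph, the ball that supports the mutation is a wide flat sheet lying between two layers of the graph. This position saves a crossing, and the saving is unavailable after mutation.

Baker and Motegi \cite{BM} study the asymptotic growth of crossing numbers in twist families. Theorem \ref{thm:visible} addresses the bounded term that asymptotics do not see. The idea of simulating graph drawings by weights, linking numbers and concentric frames is due to de Mesmay, Schaefer and Sedgwick \cite{MSS}, who used it to show that computing the crossing number of a link is NP-hard. Our example was prompted by the fact that the crossing number of graphs is additive over edge cuts of size at most three, but not of size four \cite{BCL}.

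The paper is arranged as follows. In Section \ref{section:turaev}, we bound the number of twist regions in a minimal diagram of $L(\n)$. In Section \ref{section:minimal}, we prove Theorem \ref{thm:visible}. In Section \ref{section:construction}, we construct knots from weighted ribbon graphs. In Section \ref{section:graphs}, we prove Theorem \ref{thm:graphs}. In Section \ref{section:example}, we describe the example and prove Theorem \ref{thm:main}.

\section{Twist regions and the Turaev surface}
\label{section:turaev}

In this section, we show that minimal diagrams of the links $L(\n)$ have boundedly many twist regions. By a \emph{twist region} we mean a rectangle in which the diagram is a two-strand braid $\sigma^m$ with $m\neq0$. We do not require it to be maximal. Its \emph{crossing disk} is a small vertical disk pierced once by each of the two strands, and its \emph{crossing circle} is the boundary of that disk.

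Let $D$ be a connected diagram with all-$A$ ribbon graph $\mathbb{D}$. The edges of $\mathbb{D}$ correspond to the crossings of $D$, and the faces of $\mathbb{D}$ on the Turaev surface correspond to the circles of the all-$B$ state. The $B$-resolution rounds off two opposite corners at each crossing, which we call \emph{$B$-corners}. The \emph{length} of a face is the number of $B$-corners on its circle.

\begin{lemma}
\label{lem:faces}
Let $D$ be a connected reduced diagram with $c>0$ crossings that is not a closed two-strand braid, and let $f=|F(\mathbb{D})|$. The crossings of $D$ are contained in at most $3(c-f)$ disjoint twist regions.
\end{lemma}

\begin{proof}
Since $D$ is reduced, no edge of $D$ joins a crossing to itself. Thus every face has length $\ell\geq2$. A face of length two comes from two edges of $D$ that join distinct crossings $x$ and $y$ and form a simple closed curve. The other two edges at $x$ lie on one side of this curve, and the same holds at $y$. If the two sides were different, then $x$ would be nugatory. Hence they agree, and the opposite side is a bigon of $D$. Both of its corners are $B$-corners, so the bigon is alternating.

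These bigons join the crossings into rows. No row closes up, because $D$ is not a closed two-strand braid. Each row is therefore a twist region, and at each of its two ends is a $B$-corner on a face of length at least three. The lengths of all faces add up to $2c$, so the number of such corners is
$$\sum_{\ell\geq3}\ell\ \leq\ 3\sum(\ell-2)=6(c-f).\qedhere$$
\end{proof}

\begin{proposition}
\label{prop:bounded}
There is a constant $t$ with the following property. For large $\n$, if $L(\n)$ is hyperbolic, then the crossings of any minimal diagram of $L(\n)$ are contained in at most $t$ disjoint twist regions.
\end{proposition}

\begin{proof}
Write $|\n|=\sum n_x$. We use the standard expansion of the Kauffman bracket under twisting; compare \cite{CK}. If $\delta=-A^2-A^{-2}$ and $U$ is the cup-cap tangle, then
$$\delta\langle\sigma^m\rangle=A^m(\delta\cdot 1-U)+(-A^{-3})^m\,U.$$
Therefore the defining diagram of $L(\n)$ satisfies
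$$\delta^r\langle L(\n)\rangle=\sum_{S\subseteq\{1,\dots,r\}}\pm A^{|\n|-4\sum_{x\in S}n_x}\,p_S(A),$$
where the Laurent polynomials $p_S$ do not depend on $\n$. For $S=\{1,\dots,r\}$, the polynomial $p_S$ is the bracket of a link diagram, and so it is nonzero. For large $\n$ this term contains the lowest power of $A$. The writhe is $|\n|+O(1)$, so the normalized bracket of $L(\n)$ has minimal degree $-6|\n|+O(1)$.

Let $D$ be a minimal diagram of $L(\n)$, with $c$ and $f$ as in Lemma \ref{lem:faces}. Then $c\leq|\n|+O(1)$. The bracket of $D$ has minimal degree at least $-c-2f+2$ by \cite{Kauffman}; this is the decategorified form of the bound from \cite{DL} quoted above. The writhe of $D$ is at most $c$. Hence $4c+2f\geq6|\n|-O(1)$, and it follows that $c-f$ is bounded above. A minimal diagram of a hyperbolic link satisfies the hypotheses of Lemma \ref{lem:faces}, which completes the proof.
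\end{proof}

\section{Minimal diagrams of highly twisted links}
\label{section:minimal}

In this section, we identify the twist regions supplied by Proposition \ref{prop:bounded}. We call a compact manifold with torus boundary \emph{hyperbolic} if its interior has a complete hyperbolic metric of finite volume.

We use two theorems of Thurston. First, each JSJ piece of an irreducible link exterior is Seifert fibered or hyperbolic \cite{Thurston82}. Second, suppose that some boundary tori of a hyperbolic manifold $N$ are filled along sequences of slopes, each of which eventually leaves every finite set. Then the filled manifolds are eventually hyperbolic, and the cores of the fillings are isotopic to a link of geodesics whose lengths tend to zero. Moreover, for some $\epsilon=\epsilon(N)>0$, these are eventually the only primitive closed geodesics shorter than $\epsilon$. See \cite{ThurstonNotes} and \cite[Chapter E]{BP}.

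\subsection{Short geodesics}

A \emph{cable} of a knot $\gamma$ is a fiber in a Seifert fibration of a tubular neighborhood of $\gamma$. An iterated cable is homologous in that neighborhood to $w\gamma$ with $w\neq0$, and it is isotopic there to $\gamma$ if $w=\pm1$. We say that a link $\Lambda$ in a $3$-manifold \emph{carries} a link $\gamma$ if some sublink of $\Lambda$ is isotopic to a link obtained by replacing each component of $\gamma$ by an iterated cable of it.

\begin{lemma}
\label{lem:carry}
Let $X_1,X_2,\dots$ be exteriors of hyperbolic links in $S^3$. Let $\gamma_i\subset X_i$ be a nonempty link of closed geodesics whose total length tends to zero. Let $\Lambda_i\subset X_i$ be a link whose exterior in $X_i$ is homeomorphic to a fixed manifold $N$. Then $\Lambda_i$ carries $\gamma_i$ for some $i$.
\end{lemma}

\begin{proof}
We pass to subsequences freely. Thus $X_i$ is obtained by filling a fixed set of $s$ boundary tori of $N$. We argue by induction on $s$ and then, for irreducible $N$, on the number of JSJ pieces. The case $s=0$ cannot occur, since a fixed hyperbolic manifold has a shortest closed geodesic.

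If the filling slope on some torus is constant along a subsequence, delete the corresponding component of $\Lambda_i$. The new exterior is again fixed, and induction applies. If $N$ contains an essential sphere, this sphere bounds a ball in $X_i$. Delete the components of $\Lambda_i$ inside the ball, and induction applies again. So we may assume that $N$ is irreducible and that every sequence of slopes leaves every finite set.

For a JSJ piece $Y$ of $N$, let $Y_i$ be the union of $Y$ and the adjacent filling solid tori. If $Y$ is hyperbolic, so is $Y_i$ for large $i$. If $Y$ is Seifert fibered, the slopes are eventually different from the fiber, and the fibration extends to $Y_i$ with the cores as fibers. If $N$ has only one piece, it must therefore be hyperbolic, and $\gamma_i$ is isotopic to a sublink of $\Lambda_i$ for large $i$ by Thurston's theorem. Suppose from now on that $N$ has several pieces.

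Suppose that some $Y_i$ is a solid torus for infinitely many $i$. It contains at least one component of $\Lambda_i$, and each such component is a cable of its core. Replace these components by the core. The new link has at most $s$ components, and its exterior is the closure of $N\setminus Y$, which has fewer pieces. By induction the new link carries $\gamma_i$ for some $i$, and then so does $\Lambda_i$.

Suppose next that some $Y_i$ is a collar of a component of $\partial X_i$ for infinitely many $i$. It contains at least one component of $\Lambda_i$. Delete all such components. The new exterior is homeomorphic to the closure of $N\setminus Y$, and induction applies.

In the remaining case every $Y_i$ is irreducible with incompressible boundary, so the JSJ tori of $N$ are incompressible in $X_i$. Choose one. It cuts off a collar of a component of $\partial X_i$. Tori in $S^3$ separate, so the JSJ graph is a tree, and the collar contains $Y_i$ for some leaf $Y$. This $Y_i$ is $\pi_1$-injective in the collar, and hence is homeomorphic to $T^2\times I$. Only one of its boundary tori is a JSJ torus, so $Y_i$ is itself a collar of a component of $\partial X_i$. This is a contradiction.
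\end{proof}

Let $M$ be the exterior of $L(\n)\cup C_1\cup\dots\cup C_r$. A full twist along a crossing disk is a homeomorphism of exteriors, so $M$ depends only on the parities of the $n_x$.

\begin{proof}[Proof of Theorem \ref{thm:visible}]
Suppose that the theorem fails for minimal diagrams $D_i$ of links $L(\n_i)$, where all coordinates of $\n_i$ tend to infinity. The exterior $X_i$ of $L(\n_i)$ is a filling of $M$. For large $i$ it is hyperbolic, and $C_1\cup\dots\cup C_r$ is isotopic to a link $\gamma_i$ of geodesics whose length tends to zero.

Let $\Lambda_i$ consist of the crossing circles of the twist regions given by Proposition \ref{prop:bounded}. There are finitely many connected planar arrangements of at most $t$ twist regions, and finitely many choices of parities for them. After passing to a subsequence, the exterior of $\Lambda_i$ in $X_i$ is therefore fixed. By Lemma \ref{lem:carry}, some $\Lambda_i$ carries $\gamma_i$.

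Each $C_x$ has linking number $\pm2$ with $L(\n_i)$, while each component of $\Lambda_i$ has linking number $0$ or $\pm2$ with $L(\n_i)$. So all the iterated cables involved have $w=\pm1$. Thus a sublink of $\Lambda_i$ is isotopic to $\gamma_i$, contrary to the choice of $D_i$.
\end{proof}

\subsection{Crossing disks}

Assume that $M$ is hyperbolic. Let $\Delta_x$ be the crossing disk of the box $x$, and let $\alpha_x\subset\Delta_x$ be the simple arc that joins its two punctures. This arc is unique up to isotopy. Call the box $x$ \emph{rigid} if every disk that has boundary $C_x$, meets $L(\n)$ in two points and misses the other crossing circles is isotopic to $\Delta_x$ in $M$. This property also depends only on the parities.

\begin{lemma}
\label{lem:pants}
If $x$ is not rigid, then $C_x$ bounds a disk $\Delta'$ that meets $L(\n)$ in two points, has interior disjoint from every $\Delta_y$, and has the following property. The simple arc in $\Delta'$ joining the punctures is not properly homotopic to $\alpha_x$ in $M$.
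\end{lemma}

\begin{proof}
Take a disk $\Delta'$ that violates rigidity. It and the disks $\Delta_y$ meet $M$ in incompressible pairs of pants. By a theorem of Adams \cite{Adams85}, an incompressible properly embedded pair of pants in a hyperbolic manifold is isotopic to a totally geodesic one. All the boundary curves here are meridians of $L(\n)$ or longitudes of crossing circles, so the ends of distinct geodesic representatives are disjoint far out in the cusps. Two distinct representatives can therefore meet only in simple closed geodesics, and a thrice-punctured sphere has none. So they are disjoint. The two arcs in the statement are homotopic to geodesics that lie in disjoint surfaces, and hence are not properly homotopic to each other.
\end{proof}

Here and below we use the standard fact that two systems of disjoint, pairwise nonisotopic essential surfaces in $M$ are isotopic if their components are isotopic individually. With Theorem \ref{thm:visible}, it gives the form of that theorem that we need.

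\begin{corollary}
\label{cor:disks}
For large $\n$ and every minimal diagram $D$ of $L(\n)$, there is an isotopy of $S^3$ that takes $L(\n)$ to the link drawn by $D$, and takes the disks $\Delta_x$ of all the rigid boxes to crossing disks of disjoint twist regions of $D$. \qed
\end{corollary}

\section{Knots from weighted ribbon graphs}
\label{section:construction}

In this section, we construct the knots of Theorem \ref{thm:graphs} and verify that Corollary \ref{cor:disks} applies to them.

\subsection{The construction}

Let $G$ be a weighted graph with at least two vertices, and let $m_v$ be the sum of the weights at a vertex $v$. We call $G$ \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item The graph $G$ is connected and has no loops and no cut vertices.
\item Each $m_v$ is even and at least $6$, and each vertex meets an edge of weight at least $3$.
\item Each edge cut has total weight at least $4$.
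\end{enumerate}
In a \emph{drawing} of $G$, the vertices are distinct points of the sphere, and the edges are immersed arcs in general position whose interiors avoid the vertices. A \emph{diagram} is a drawing in which no edge crosses itself, together with over and under information.

Let $\mathcal{D}$ be a diagram of an admissible graph $G$, and fix an integer $W\geq2\cost(\mathcal{D})+4$. The blackboard framing thickens $G$ to a ribbon graph, represented by a surface $\Sigma\subset S^3$ made of vertex disks and edge bands. We draw two families of curves on $\Sigma$.

In the disk of each vertex $v$, draw concentric circles $R_{v,1},\dots,R_{v,W}$, numbered from the outside in. These are the \emph{rings}. Along the band of each edge $e$, draw $\omega(e)$ parallel arcs, and continue them radially across all the rings at both ends. These are the \emph{lanes}. Inside $R_{v,W}$, join the $m_v$ ends of lanes in adjacent pairs by disjoint arcs, called \emph{caps}. The lanes and caps form a closed $1$-manifold $P$. Orient $P$ and the rings arbitrarily.

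The union of $P$ and the rings is a connected four-valent graph $\Gamma$. We call its vertices \emph{nodes}, and write $\nu$ for their number. A node is \emph{good} if it does not lie on an outermost ring, or if its lane lies between two other lanes of the same edge. At a good node, each of the four adjacent regions of $\Sigma\setminus\Gamma$ is a disk bounded by a cycle of $\Gamma$.

Let $n$ be odd. Replace each node by a box with $n$ positive crossings, with the two incoming edges at one end and the two outgoing edges at the other. The result is a link $L$. Its components follow the rings and the components of $P$, and we keep these names for them. If $\Theta$ is a set of good nodes, let $L_\Theta$ be obtained by using $n-1$ crossings at the nodes of $\Theta$. The number of crossings in its boxes is $\beta_n=\nu n-|\Theta|$, and its evident diagram shows that
\begin{equation}
\label{eq:upper}
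c(L_\Theta)\leq\beta_n+\cost(\mathcal{D}).
\end{equation}

Consider the graph whose vertices are the components of $L$ and whose edges are the good nodes. It is connected, because $G$ is connected, $R_{v,2}$ meets every lane at $v$, and every ring has a good node. If $\Theta$ is a spanning tree of this graph, then $L_\Theta$ is a knot. We denote it by $K_n$.

The two nodes at the ends of a cap form a \emph{cap pair}. They are joined by the cap and by an edge of the innermost ring. If these two edges point in the same direction, then the two boxes lie end to end, and from now on we regard them as a single box. With this convention, let $M$ be the exterior of the union of $L_\Theta$ and one crossing circle for each box.

\subsection{Small cuts}

\begin{lemma}
\label{lem:cuts}
Let $S$ be a nonempty proper set of nodes, joined to its complement by at most four edges of $\Gamma$. Then there are exactly four such edges, and $S$ or its complement is a single node, a cap pair, or the set of all nodes in some collection of vertex disks.
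\end{lemma}

\begin{proof}
Call a ring \emph{split} if it has nodes on both sides of the cut. A split ring contains at least two edges of the cut, so each vertex disk contains an unsplit ring. Two unsplit rings in one vertex disk are joined by at least six disjoint radial paths, so they lie on the same side. This assigns a side to each vertex of $G$.

If both sides occur, then condition (3) gives four lanes that join unsplit rings on opposite sides. They account for the whole cut. So no ring is split, and $S$ is of the third type.

Otherwise we may assume that all unsplit rings are outside $S$. Every node of $S$ lies on a split ring, and on a component of $P$ that also has nodes outside $S$. So the cut consists of two edges of one ring and two edges of $P$. The nodes of $S$ lie on that ring and are consecutive along $P$. Hence $S$ is a single node or a cap pair.
\end{proof}

\begin{lemma}
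\label{lem:flype}
Suppose that a sphere contains $\Delta_x$, misses all other boxes, and meets $L_\Theta$ transversely in at most two points outside $\Delta_x$. Then all the other boxes lie on one side of it.
\end{lemma}

\begin{proof}
Let $S$ and $S'$ be the sets of nodes in the other boxes on the two sides, and suppose that both are nonempty. Pushing the sphere off $x$ in either direction shows that Lemma \ref{lem:cuts} applies to both sets. Their union omits only the one or two nodes of $x$. Each vertex disk has at least $24$ nodes, so neither set is of the third type. After exchanging $S$ and $S'$ if necessary, $S$ is therefore a single node $u$, and $\{u,x\}$ is a cap pair.

The two edges from $u$ to $S'$ account for both of the additional intersection points. Thus the two edges between $u$ and $x$ attach to the same end of $x$, and so point in the same direction. But then $u$ and $x$ form a single box, a contradiction.
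\end{proof}

\subsection{Hyperbolicity}

A diagram is \emph{twist-reduced} if every simple closed curve that meets it only in two crossings, passing through opposite corners of each, bounds a row of bigons between them. We use the following theorem of Adams, Agol and D.~Thurston, in the form given by Futer and Purcell \cite[Theorem 2.4]{FP}; see also \cite{Adams86}. If a connected, prime, twist-reduced diagram has at least two maximal twist regions, then adding a crossing circle at each of them produces a hyperbolic link. The next proof is a gluing argument in the style of Myers \cite{Myers}.

\begin{proposition}
\label{prop:hyperbolic}
If the exterior of the spatial graph $G$ is a handlebody, then $M$ is hyperbolic.
\end{proposition}

\begin{proof}
Choose a ball $B_v$ around each vertex disk, containing its boxes and crossing circles. Put $M_v=M\cap B_v$ and $F_v=M\cap\partial B_v$, and let $Q$ be the closure of the rest of $M$. Thus $Q$ is the exterior of the spatial graph $\widehat{G}$ whose vertices are the balls and whose edges are the lanes. Adding a parallel copy of an edge adds a $1$-handle to the exterior, so $Q$ is a handlebody.

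The double of $M_v$ along $F_v$ is the exterior of a link with a crossing circle at every box. The diagram of this link is planar outside the boxes, and its boxes are arranged as in our construction for the admissible graph with two vertices and one edge of weight $m_v$. We may assume that each box has at least three crossings. The diagram is prime by Lemma \ref{lem:cuts}. A curve that meets it only in two crossings must pass across the boxes containing them, from side to side. If these boxes were distinct, we could push the curve off one of them in either direction, and one choice would contradict Lemma \ref{lem:flype}. So the diagram is twist-reduced, and its boxes are its maximal twist regions. Hence the double is hyperbolic.

Doubling disks and annuli now gives the usual consequences. The surface $F_v$ is incompressible in $M_v$, and every incompressible torus in $M_v$ is boundary parallel. Every incompressible annulus in $M_v$ with boundary in $F_v$ is either parallel into $F_v$ or is a tube around an arc of $L_\Theta\cap B_v$. The surface $F_v$ is also incompressible in $Q$, since a compressing disk would separate the lanes at $v$ and show that $v$ is a cut vertex of $G$.

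Each crossing circle has nonzero linking number with the components that pass through it, and $\Gamma$ is connected. So the link is nonsplit and $M$ is irreducible. Let $T\subset M$ be an incompressible torus that meets $\bigcup F_v$ minimally. If it misses $\bigcup F_v$, then it lies in some $M_v$ and is boundary parallel.

Otherwise $T$ is cut into incompressible annuli, none of which is parallel into any $F_v$. Those in the $M_v$ are tubes, so all their boundary curves are meridians. An annulus in $Q$ can therefore be capped off to a sphere that meets $\widehat{G}$ in two points. By condition (3), this sphere bounds a ball that meets $\widehat{G}$ in a single arc. The arc is unknotted, since $Q$ contains no incompressible torus. So this annulus is a tube as well, and $T$ is boundary parallel.

Thus $M$ is irreducible and atoroidal. It has more than three boundary components, so it is not Seifert fibered. Therefore it is hyperbolic.
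\end{proof}

\begin{proposition}
\label{prop:rigid}
If $M$ is hyperbolic, then the box of every good node is rigid.
\end{proposition}

\begin{proof}
Suppose that such a box $x$ is not rigid, and take $\Delta'$ from Lemma \ref{lem:pants}. Shrink each of the other boxes into a thin neighborhood of its crossing disk, so that it misses $\Delta'$. By Lemma \ref{lem:flype}, the sphere $\Delta_x\cup\Delta'$ bounds a ball $B$ that contains no other box. Hence $B$ meets $L_\Theta$ in initial segments of the two edges of $\Gamma$ at one end of $x$.

The region of $\Sigma\setminus\Gamma$ between those two edges is a disk. Extend it along the twisted band in the box $x$ to a disk $\varphi$ with $\varphi\cap\Delta_x=\alpha_x$. The interior of $\varphi$ misses $L_\Theta$, and $\partial\varphi$ meets $\Delta'$ exactly in its two punctures. So $\varphi\cap\Delta'$ consists of an arc $\alpha'$ joining the punctures, together with some circles.

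Each of these circles has linking number zero with $L_\Theta$, since it bounds a disk in $\varphi$. It cannot separate the two punctures in $\Delta'$, and it cannot enclose both, because they have the same sign. So it bounds a disk in $\Delta'$ that misses $\alpha'$, and we may remove all the circles by surgery on $\varphi$. The part of $\varphi$ between $\alpha_x$ and $\alpha'$ now lies in $B$, and so misses all crossing circles. It gives a proper homotopy in $M$ from $\alpha_x$ to $\alpha'$, contrary to Lemma \ref{lem:pants}.
\end{proof}

\section{The connection to crossing numbers of graphs}
\label{section:graphs}

In this section, we extract a faithful drawing of $G$ from a minimal diagram of $L_\Theta$.

\begin{theorem}
\label{thm:transfer}
In the setting of Section \ref{section:construction}, suppose that $M$ is hyperbolic. Then $c(L_\Theta)\geq\beta_n+\fcr(G)$ for all large odd $n$.
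\end{theorem}

\begin{proof}
Write $c(L_\Theta)=\beta_n+h$. Then $h\leq\cost(\mathcal{D})$ by \eqref{eq:upper}. Apply Corollary \ref{cor:disks} and Proposition \ref{prop:rigid} to a minimal diagram of $L_\Theta$. For each node of $\Theta$, insert a positive half twist next to its crossing disk. This operation is determined by the disk, so it turns $L_\Theta$ into $L$. We obtain a diagram $D$ of $L$ with $\nu n+h$ crossings. In this diagram the arcs $\alpha_x$ at all good nodes are drawn as disjoint segments without crossings. Each of them joins a ring to $P$.

Call a crossing of $D$ \emph{regular} if it is a positive crossing between a ring and $P$, and \emph{irregular} otherwise. The linking number of $P$ with the union of the rings is $\nu n/2$. So there are at least $\nu n$ regular crossings, and at most $h$ irregular ones.

\medskip
\noindent\emph{Choosing rings.} For $3\leq j\leq W-1$, let the \emph{level} $(v,j)$ consist of the ring $R_{v,j}$ and the $m_v$ segments of lanes that run from the arcs $\alpha_x$ on $R_{v,j-1}$ to the arcs $\alpha_x$ on $R_{v,j}$. There are $W-3>2h$ levels at $v$, and each crossing involves at most two levels. So we may choose a level $(v,j)$ that is involved in no irregular crossing. Write $R_v$ for its ring. The rings $R_v$ are drawn in $D$ as disjoint simple closed curves.

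Let $P_v$ be the part of $P$ outside $R_{v,j-1}$, cut off at the arcs $\alpha_x$ on that ring. We claim that $R_v$ does not cross $P_v$ in $D$. Each component of $P_v$ is either closed, or can be closed up using two arcs $\alpha_x$ and an arc of $R_{v,j-1}$. The resulting knot misses a ball containing $R_v$, so it has linking number zero with $R_v$. All of its crossings with $R_v$ are regular, and hence positive. Therefore there are none, which proves the claim.

\medskip
\noindent\emph{Choosing lanes.} For each edge $e=uv$ of $G$, choose one of its $\omega(e)$ lanes. Let $\lambda_e$ be the path from $R_u$ to $R_v$ made of a segment of this lane and two arcs $\alpha_x$. By the claim, the projection of $\lambda_e$ misses $R_w$ for $w\neq u,v$, and it crosses $R_u$ and $R_v$ only within the chosen levels at $u$ and $v$ respectively.

Trim this projection at its last point on $R_u$ and at its first point on $R_v$. The discarded parts contain no crossings between lanes, because such crossings are irregular. On each $R_v$, choose an arc containing the ends of all the trimmed paths at $v$, and contract that arc to a point. The result is a drawing of $G$ in the sphere, whose crossings are exactly the crossings of $D$ among the paths $\lambda_e$.

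This drawing is faithful. Indeed, a cycle $Z$ of $G$ lifts to a knot $\widetilde{Z}$ made of paths $\lambda_e$ and arcs of the rings $R_v$. This knot is homotopic to $Z$ in a neighborhood of the disks and bands of $Z$. For disjoint cycles we therefore have $\lk(\widetilde{Z},\widetilde{Z}')=\lk(Z,Z')$. Every crossing between $\widetilde{Z}$ and $\widetilde{Z}'$ in $D$ is a crossing of two paths $\lambda_e$, and so appears in the drawing.

Finally, choose the lanes independently and uniformly at random. A crossing of $D$ between lanes of distinct edges $e$ and $f$ appears in the drawing with probability at most $1/(\omega(e)\omega(f))$, and it then costs $\omega(e)\omega(f)$. Such a crossing is irregular, so the expected cost is at most $h$. Hence $\fcr(G)\leq h$.
\end{proof}

Theorem \ref{thm:graphs} follows from Proposition \ref{prop:hyperbolic}, Theorem \ref{thm:transfer}, inequality \eqref{eq:upper} and Thurston's Dehn filling theorem.

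\section{An example}
\label{section:example}

In this section, we describe two mutant weighted graphs, bound the costs of their drawings, and prove Theorem \ref{thm:main}.

\subsection{The graphs $H$ and $H'$}

The spatial graph $H$ is shown on the left of Figure \ref{fig:H}. It has a vertex at $\infty$ and six vertices
$$b=(-1,1),\quad v_1=(-1,2),\quad v_2=(1,3),\quad v_3=(-1,4),\quad v_4=(1,5),\quad d=(1,6).$$
Each $v_i$ is joined to $\infty$ by a horizontal edge $\ell_i$ going left and a horizontal edge $r_i$ going right. There are vertical edges $p=v_1v_3$ and $q=v_2v_4$. The \emph{lower tree} consists of $\ell_1,r_1,\ell_3,r_3,p$ and lies at height $-1$. The \emph{upper tree} consists of $\ell_2,r_2,\ell_4,r_4,q$ and lies at height $1$. Their weights are as follows.
$$
\begin{array}{c|ccccc|ccccc}
\text{edge}&\ell_1&r_1&\ell_3&r_3&p&\ell_2&r_2&\ell_4&r_4&q\\ \hline
\text{weight}&30&31&30&30&30&6&8&8&6&6
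\end{array}
$$
The remaining six edges have weight one and are called \emph{light}. The edges $e$ and $e'$ join $b$ to $d$ along the left and right parts of the boundary of the rectangle $[-2,2]\times[1,6]$, at height $0$. The edge $t$ runs from $b$ down the page to $\infty$, and $t'$ joins $b$ to $v_1$. The parallel edges $s$ and $s'$ join $d$ to $v_4$, with $s$ on the left.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.72,every node/.style={font=\small},
 over/.style={preaction={draw=white,line width=5pt}}]
\begin{scope}
\draw[very thick] (-3,2)--(3,2) (-3,4)--(3,4) (-1,2)--(-1,4);
\draw[blue] (-1,.1)--(-1,2);
\draw[blue,over] (-2,1) rectangle (2,6);
\draw[blue] (1,6) to[bend right=45] (1,5);
\draw[blue] (1,6) to[bend left=45] (1,5);
\draw[very thick,red,over] (-3,3)--(3,3) (-3,5)--(3,5) (1,3)--(1,5);
\foreach \x/\y in {-1/1,-1/2,1/3,-1/4,1/5,1/6}{\fill (\x,\y) circle (4.5pt);}
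\foreach \i/\y in {1/2,2/3,3/4,4/5}{
 \node[left] at (-3,\y) {$\ell_{\i}$};
 \node[right] at (3,\y) {$r_{\i}$};}
\node[below right] at (-1,1) {$b$};
\node[above] at (1,6.05) {$d$};
\node[above right] at (-1,2) {$v_1$};
\node[below] at (1,2.95) {$v_2$};
\node[above] at (-1,4.05) {$v_3$};
\node[below left] at (1,5) {$v_4$};
\node[left] at (-1,3.5) {$p$};
\node[right] at (1,3.5) {$q$};
\node[left] at (-1,.4) {$t$};
\node[right] at (-1,1.55) {$t'$};
\node[left] at (.8,5.5) {$s$};
\node[right] at (1.15,5.55) {$s'$};
\node[left] at (-2,5.7) {$e$};
\node[right] at (2,1.3) {$e'$};
\end{scope}
\begin{scope}[xshift=8cm]
\draw[very thick] (-3,2)--(3,2) (-3,4)--(3,4) (-1,2)--(-1,4);
\draw[blue] (-1,.1)--(-1,2);
\draw[blue,over] (-1,1)--(-.3,1)--(-.3,1.5)--(-1.9,1.5)--(-1.9,5.6)
 --(-.2,5.6)--(-.2,6.6)--(1.8,6.6)--(1.8,6)--(1,6);
\draw[blue,over] (-1,1)--(-2.4,1)--(-2.4,6)--(1,6);
\draw[blue] (1,6) to[bend right=45] (1,5);
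\draw[blue] (1,6) to[bend left=45] (1,5);
\draw[very thick,red,over] (-3,3)--(3,3) (-3,5)--(3,5) (1,3)--(1,5);
\foreach \x/\y in {-1/1,-1/2,1/3,-1/4,1/5,1/6}{\fill (\x,\y) circle (4.5pt);}
\node[left] at (-2.4,5.7) {$e$};
\node[right] at (-.3,1.25) {$e'$};
\end{scope}
\end{tikzpicture}
\caption{\textbf{Left:} A diagram of $H$ of cost $509$. The lower tree is black and the upper tree is red. \textbf{Right:} A diagram of $H$ of cost $510$.}
\label{fig:H}
\end{figure}

The two crossings between the trees cost $360$. The crossings on $e$ cost $74$, and those on $e'$ cost $75$. So this diagram has cost $509$. Consider the edge-disjoint cycles
$$Z=t\cup e'\cup s'\cup r_4\qquad\text{and}\qquad Z'=r_1\cup t'\cup e\cup s\cup q\cup r_2.$$
They touch without crossing at their common vertices, so they can be separated there. They cross twice: $e'$ passes over $r_1$ and under $r_2$. Hence $\lk(Z,Z')=\pm1$.

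The interior of the rectangle misses $H$. Push $e'$ across the rectangle until it runs next to $e$. It then passes over $t'$ and under $s$ and $s'$. Sweep the part under $s$ and $s'$ beneath the vertex $d$, so that it passes under $e$ instead. This gives the diagram on the right of Figure \ref{fig:H}, of cost $360+2\cdot74+2=510$.

Now slide $d$, together with the adjacent crossing, along the parallel edges $e$ and $e'$ until it is next to $b$. The edges $s$ and $s'$ follow it, and the cost is still $510$. In the resulting diagram there is a disk $O$ that contains $b$, $d$, $e$, $e'$ and the two crossings between light edges. Its boundary meets the diagram in four points, which lie on $t$, $t'$, $s$ and $s'$, with the first two adjacent. These isotopies move only light edges and the vertex $d$, and they keep a disk around $d$ horizontal.

Rotate $O$ by $\pi$ in the plane. This gives a diagram of cost $510$ of a spatial graph $H'$. We name the four edges that cross $\partial O$ after their parts outside $O$. Thus in $H'$ the edges $t$ and $t'$ end at $d$, while $s$ and $s'$ end at $b$, where they alternate with $e$ and $e'$.

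Each of $Z$ and $Z'$ meets $O$ in one arc. The rotation permutes the two pairs of endpoints, and it either preserves the orientations of both arcs or reverses both. So it preserves their linking number. We obtain two cycles of $H'$, again denoted $Z$ and $Z'$, with $\lk(Z,Z')=\pm1$. They use only the light edges and $r_1,r_2,r_4,q$.

\subsection{Bounds on the cost}

In a \emph{disk drawing} of $H$ or $H'$, the vertices are disjoint disks in the sphere and the edges are simple arcs outside these disks. The edges must meet each disk in the cyclic order given by the diagram, or in its reverse.

\begin{lemma}
\label{lem:cost}
Every disk drawing of $H$ or $H'$ has cost at least $509$. In a disk drawing of $H'$ of cost $509$, the cycles $Z$ and $Z'$ cross at most once.
\end{lemma}

\begin{proof}
Take a disk drawing of either graph of cost at most $509$, and let $\Omega$ be the complement of the disk $\infty$. The light edges form two edge-disjoint paths $t\cup e\cup s$ and $t'\cup e'\cup s'$, which we regard as ending at $v_4$.

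A crossing between two lower edges costs at least $900$. So the lower tree is embedded, and it cuts $\Omega$ into four regions: \emph{south} between $\ell_1$ and $r_1$, \emph{west} between $\ell_1$ and $\ell_3$, \emph{east} between $r_1$ and $r_3$, and \emph{north} between $\ell_3$ and $r_3$. Any two of them share exactly one edge, except for south and north, which share none. The cyclic orders at $\infty$ and $v_1$ show that both light paths start in the south. They also show that $\ell_2$ reaches $\partial\Omega$ in the west, $r_2$ in the east, and $\ell_4$ and $r_4$ in the north.

Let $\mu$ be the sum, over all crossings between an upper and a lower edge, of the weight of the upper edge. These crossings cost at least $30\mu$. At least one of $\ell_2$ and $r_2$ crosses a lower edge. If $v_4$ were not in the north, we would have $\mu\geq6+8+6$, for a cost of at least $600$. So $v_4$ is in the north. According as $v_2$ is in the east, west, north or south, we then have
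$$\mu\geq12,\qquad\mu\geq14,\qquad\mu\geq14\qquad\text{or}\qquad\mu\geq26.$$
Each light path crosses at least two lower edges. This accounts for a cost of at least $360+120=480$, and at most $29$ remains. We draw three conclusions.
\begin{enumerate}
\item The vertex $v_2$ is in the east, and the only crossings between the trees are one of $\ell_2$ with $p$ and one of $q$ with $r_3$.
\item Each light path has exactly two crossings with the lower tree, either with $\ell_1$ and $\ell_3$ or with $r_1$ and $r_3$.
\item No two upper edges cross, since that would cost at least $36$.
\end{enumerate}

The upper tree is therefore embedded, and it too cuts $\Omega$ into four regions. No upper edge crosses $\ell_1$, so both light paths start in the region between $\ell_2$ and $r_2$. By the cyclic order at $v_4$, they end in the region between $\ell_4$ and $r_4$. The crossings of each path with the upper tree thus cost at least $14$. Equality holds only if the path has exactly two such crossings, either with $\ell_2$ and $\ell_4$ or with $r_2$ and $r_4$.

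Let $a$ be the number of light paths that cross $r_1$, and let $a'$ be the number of crossings between light edges. Since $r_1$ has weight $31$, the total cost is at least
$$508+a+a'.$$

Extend cycles through the vertex disks to closed curves. In $H$, the curves $e\cup e'$ and $t\cup t'\cup r_1$ share only the disk $b$, in which they cross once. They must cross again elsewhere, so $a+a'\geq1$. In $H'$, the same argument applies to $e\cup e'$ and $s\cup s'$, and gives $a'\geq1$. This proves the first statement.

For a drawing of $H'$ of cost $509$, we must have $a'=1$ and $a=0$, and all of the estimates above are equalities. Both light paths cross $\ell_1$ and $\ell_3$, so they avoid the east region of the lower tree. By (1), that region contains all of $r_2$. Hence the upper edges crossed by the paths are $\ell_2$ and $\ell_4$. It follows that $r_1,r_2,r_4,q$ cross neither each other nor any light edge. So there is only one crossing among the edges of $Z\cup Z'$.
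\end{proof}

\subsection{Mutant knots}

Fix $k\geq1$. Form the one-point union of $k$ copies of a diagram of $H$ at their vertices $\infty$, without creating crossings. Replace every vertex by a small circle, its \emph{rim}, on which the edges end in their cyclic order. The result is a trivalent spatial graph $G_k$. Define $G_k'$ from $H'$ in the same way. In each copy, $Z$ and $Z'$ extend along the rims to disjoint cycles with linking number $\pm1$.

The weights at the vertices $v_1,v_2,v_3,v_4,b,d,\infty$ of $H$ add up to $92$, $20$, $90$, $22$, $4$, $4$ and $150$ respectively. These sums are even. So we can give each rim edge weight $510k$ or $510k+1$ in such a way that the sum at every trivalent vertex is even. We use the same weights for $G_k'$.

Both graphs are admissible. They are connected, trivalent and without loops or bridges, so they have no cut vertices. A cut of weight less than six consists of light edges. In each copy that it meets, it separates the rim of $b$, the rim of $d$, or both from the rest. So it has weight at least four.

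\begin{proposition}
\label{prop:fcr}
We have $\fcr(G_k)\geq509k$ and $\fcr(G_k')\geq510k$.
\end{proposition}

\begin{proof}
Consider a faithful drawing of either graph of cost less than $510k$. No rim edge crosses another edge. Make every edge simple by deleting loops from it. This creates no crossings, and the rims become disjoint simple closed curves.

Fix one of the $k$ copies. Each of $H$ and $H'$ remains connected when any vertex is deleted. So for each of the seven rims of this copy, the rest of the copy lies on one side of it. The disks on the other sides are disjoint, and they give a disk drawing. By Lemma \ref{lem:cost}, the crossings within this copy cost at least $509$ in the original drawing.

Suppose that they cost exactly $509$ in a copy of $H'$. Then no crossing between distinct edges of this copy was lost when loops were deleted. By Lemma \ref{lem:cost}, the cycles $Z$ and $Z'$ cross at most once in the original drawing. This contradicts faithfulness. Summing over the copies gives both inequalities.
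\end{proof}

\begin{lemma}
\label{lem:handlebody}
The exterior of $G_k$ is a handlebody.
\end{lemma}

\begin{proof}
Suppose that a cycle of a spatial graph bounds a disk whose interior misses the graph. Then the exterior of the graph is obtained by adding a $1$-handle to the exterior of the graph with one edge of that cycle deleted. Contracting an edge that is not a loop does not change the exterior. Applying these facts to the rims reduces the lemma to the one-point union of the copies of $H$. Its exterior is a boundary connected sum, so it suffices to treat $H$.

Use the regions of the plane at height $-1$ to delete $\ell_1$, $\ell_3$ and $r_3$, and then retract $p$. Use the plane at height $1$ to delete $\ell_2$, $r_2$ and $\ell_4$, and then retract $q$. Delete $s$ using the bigon between $s$ and $s'$, and delete $e$ using the rectangle. What remains is a theta graph with vertices $b$ and $\infty$ and edges $t$, $t'\cup r_1$ and $e'\cup s'\cup r_4$. Its diagram has two crossings. The crossing of $r_4$ with $e'$ is removed by a Reidemeister I move, and the crossing of $e'$ with $r_1$ is removed by a twist at $b$. So the theta graph is planar, and its exterior is a handlebody.
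\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the diagram of $G_k$ of cost $510k$ that contains $k$ copies of the disk $O$. Apply the construction of Section \ref{section:construction} with $W=1020k+4$ to obtain knots $K_n$. The manifold $M$ is hyperbolic by Lemma \ref{lem:handlebody} and Proposition \ref{prop:hyperbolic}.

The isotopy to the diagram of cost $509k$ carries the rims along horizontally and otherwise moves only light edges. Each light edge has a single lane, so the twisting of its band does not affect the knot. Hence $K_n$ has a diagram with $\beta_n+509k$ crossings. By Theorem \ref{thm:transfer} and Proposition \ref{prop:fcr}, for large odd $n$ we have
$$c(K_n)=\beta_n+509k.$$

The boundary of each disk $O$ meets the knot diagram in exactly four points. Rotating these $k$ disks by $\pi$ is therefore a set of mutations in disjoint balls, and it produces a knot $K_n'$. At each disk, two of the four strands point inward and two point outward. The rotation preserves this pattern or reverses it. In the second case, we reverse the orientations of all lanes, caps and rings in the disk. This does not affect the boxes or the signs of their crossings. Thus $K_n'$ is given by the construction of Section \ref{section:construction} for the diagram of $G_k'$ of cost $510k$, with the same $W$, $\Theta$ and $\beta_n$.

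The union of $K_n'$ and its crossing circles is obtained from the corresponding link for $K_n$ by the same mutations. Ruberman \cite{Ruberman} proved that a mutant of a hyperbolic link is hyperbolic. So Theorem \ref{thm:transfer} applies to $K_n'$ as well. With Proposition \ref{prop:fcr} and \eqref{eq:upper}, it gives
$$c(K_n')=\beta_n+510k$$
for large odd $n$. Both knots are hyperbolic for large $n$ by Thurston's Dehn filling theorem. Their crossing numbers differ by $k$ and tend to infinity with $n$, so we obtain infinitely many pairs.
\end{proof}

\begin{remark}
The proof of Lemma \ref{lem:carry} passes to subsequences, so it gives no explicit value of $n$. We do not know the smallest crossing number of a pair as in Theorem \ref{thm:main}, or whether a single mutation can change the crossing number by an arbitrarily large amount. The argument does not decide whether the Turaev genus is invariant under mutation.
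\end{remark}

\end{document}
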